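\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\begin{document}
\def\be{\begin{equation}} \def\ee{\end{equation}}
\def\P{\mathbb P} \def\E{\mathbb E} \def\Z{\mathbb Z}
\def\ep{\varepsilon} \def\dl{\delta} \def\ka{\kappa} \def\ph{\varphi}
\def\la{\lambda} \def\iy{\infty} \def\pl{\partial} \def\noi{\noindent}
\def\qed{\hfill$\Box$\medskip} \def\one{{\bf 1}} \def\cA{{\cal A}}
\def\cE{{\cal E}} \def\cT{{\cal T}} \def\cG{{\cal G}}
\def\tL{\tilde L} \def\tP{\tilde P} \def\hh{\hat h}

\hfill Claude. Autonomous unpublished manuscript

\begin{center}{\Large\bf Asymptotics in Non-Attractive Lattice Gases\\[1ex] with Step Initial Profile}\end{center}

\begin{abstract}
Tracy and Widom proved that particle positions in ASEP with step initial condition have the limiting distribution $F_2$. We obtain this law for lattice gases that are neither exactly solvable nor attractive. The exchange rates are arbitrary nondegenerate rates of finite range which preserve the Bernoulli measures and have mean current proportional to $\rho(1-\rho)$. There is no small parameter. Initially the density jumps at the origin between two values in $(0,1)$, so that a rarefaction fan opens. We show that the mean distance of the height from its hydrodynamic limit is of order $t^{1/3}$. Outside a vanishing fraction of the fan the height converges to the Airy process and the particle positions converge to $F_2$.
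\end{abstract}

\begin{center}{\bf I. Introduction}\end{center}

In \cite{TW} Tracy and Widom showed that a particle in the rarefaction fan of the asymmetric simple exclusion process (ASEP) fluctuates on the scale $t^{1/3}$, and that the limit is the distribution $F_2$ of \cite{TW1}. Johansson \cite{Jo} had done this for the totally asymmetric process (TASEP). KPZ scaling theory \cite{KMH} predicts the same limit for a general driven lattice gas, with constants determined by the stationary current and compressibility alone. Here we prove this for a class of lattice gases in which there is, in general, neither an exact formula nor an order-preserving coupling.

A configuration is an element $\eta$ of $\{0,1\}^\Z$. For $x<y$ the contents of the sites $x$ and $y$ are exchanged at rate $q_{x,y}(\eta)\ge0$, and the result is denoted by $\eta^{x,y}$. Let $\pi_\rho$ be the Bernoulli product measure of density $\rho$. We assume the following.

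\medskip
\noi(H1) The rates are translation invariant, only finitely many of the $q_{0,y}$ are nonzero, and each depends on finitely many sites. Also $q_{0,1}(\eta)+q_{0,1}(\eta^{0,1})>0$ whenever $\eta_0\ne\eta_1$.

\noi(H2) Every $\pi_\rho$ is invariant.

\noi(H3) For some $\gamma>0$ the mean current to the left is
\[\int\sum_{x\le0<y}q_{x,y}(\eta)\,(\eta_y-\eta_x)\,d\pi_\rho=\gamma\,\rho\,(1-\rho).\]

These hold for every finite-range exclusion process with a drift to the left that allows a nearest neighbor jump. They continue to hold if we add any finite-range rates, however large, which satisfy $q_{x,y}(\eta)=q_{x,y}(\eta^{x,y})$. An example is ASEP in which $x$ and $x+1$ are also exchanged at rate $b\,\eta_{x+3}$. For $b>0$ this process preserves neither the order of configurations nor the order of height functions.

Fix $0<\rho_-<\rho_+<1$. At time zero the sites are occupied independently, with probability $\rho_-$ for $x\le0$ and $\rho_+$ for $x>0$. The height $h_t$ is defined by $h_t(x)-h_t(x-1)=\eta_x(t)$, by $h_0(0)=0$, and by the rule that $h_t(x)-h_0(x)$ is the net number of particles that have crossed the bond $(x,x+1)$ to the left. We interpolate it linearly. Throughout we write
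\[\xi=\xi(\rho)=2\rho-1,\qquad \chi=\chi(\rho)=\rho\,(1-\rho).\]
At time $t/\gamma$ the {\it fan} consists of the points $\xi t$ with $\rho_-\le\rho\le\rho_+$. The first result is a rate of convergence in the hydrodynamic limit.

\medskip
\noi{\bf Theorem 1}. There are $C,c>0$ such that for large $t$, with probability at least $1-e^{-t^c}$,
\[\int_{\rho_-}^{\rho_+}\big|h_{t/\gamma}(\xi t)-\rho^2t\big|\,d\rho\le C\,t^{1/3}.\]

The second result identifies the fluctuations, and shows that this rate cannot be improved. Let $\cA$ be the stationary Airy process \cite{PS}, whose one-point distribution is $F_2$, and set
\[X_t(\rho,u)=\frac{(t+x)^2/4t-h_{t/\gamma}(x)}{\chi^{2/3}\,t^{1/3}},\qquad x=\xi t+2\chi^{1/3}t^{2/3}u.\]

\noi{\bf Theorem 2}. For all real $u_1,\ldots,u_n$ and $s_1,\ldots,s_n$,
\[\lim_{t\to\iy}\int_{\rho_-}^{\rho_+}\Big|\P\big(X_t(\rho,u_i)\le s_i,\ i\le n\big)-\P\big(\cA(u_i)\le s_i,\ i\le n\big)\Big|\,d\rho=0.\]

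For the third result let $x_m(t)=\min\{x\in\Z:h_t(x)\ge m\}$. This is the position of the $m$th particle when the labels are kept in order. The constants are those of \cite{TW}:
\[\sigma=m/t,\qquad c_1=-1+2\sqrt\sigma,\qquad c_2=\sigma^{-1/6}(1-\sqrt\sigma)^{2/3}.\]

\noi{\bf Theorem 3}. We have
\[\lim_{t\to\iy}\ \frac1t\sum_{\rho_-^2t<m<\rho_+^2t}\ \sup_s\left|\,\P\left(\frac{x_m(t/\gamma)-c_1t}{c_2\,t^{1/3}}\le s\right)-F_2(s)\right|=0.\]

Thus the law $F_2$ holds uniformly for all but $o(t)$ of the particles in the fan. The theorems fall short of the full prediction in three ways. We do not prove convergence along each individual ray, we exclude the densities $0$ and $1$, and the current must be the parabola (H3).

For TASEP with our initial condition the limits were found by Ben Arous and Corwin \cite{BC} and by Corwin, Ferrari and P\'ech\'e \cite{CFP}. For ASEP with general initial conditions see Aggarwal, Corwin and Hegde \cite{ACH}. The closest work on processes that are not solvable is that of Quastel and Valk\'o \cite{QV} and of Quastel and Sarkar \cite{QS}, who compare finite-range exclusion with TASEP by means of the Dirichlet form. The first paper finds the order of the diffusivity in equilibrium. The second, in the form used by Dauvergne and Zhang \cite{DZ}, gives limit laws in a perturbative regime around TASEP, for random initial data near equilibrium. Those processes are attractive. Ours need not be, they are at a fixed distance from TASEP, and their initial law is singular with respect to every $\pi_\rho$.

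We too compare generators. The error in the comparison is a pairing of two gradients. One belongs to the density of the lattice gas and the other to a solution of the backward equation for TASEP. An entropy estimate shows that Schwarz's inequality bounds the pairing by a quantity of the same order as the main term. The key fact is that the two gradients live on different configurations. The second is carried by points where the height looks like a valley on many scales, and the first is small at such points. For TASEP this follows from a branching formula, and we show that the property survives any finite change of the rates.

\begin{center}{\bf II. Preliminaries}\end{center}

We rescale time so that $\gamma=1$. We write $\ka=t^{1/3}$, $I_0=[\rho_-,\rho_+]$ and $\mu(\rho)=\log\frac\rho{1-\rho}$, so that $d\mu=d\rho/\chi$. The letters $C,c$ denote positive constants which do not depend on $t$, and $t$ is large. A quantity is {\it negligible} if it is $O(t^{-N})$ for every $N$. We omit the rounding of points to integers when it changes heights by $O(1)$.

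The hydrodynamic profile is $\bar h_s(x)=\max_{\rho\in I_0}(\rho x+s\chi)$. We call the maximizer $\rho(s,x)$ and put $\hh_s=h_s-\bar h_s$. Then $\bar h_s(\xi s)=\rho^2s$, and for $\rho\in I_0$
\be\Delta_s(x,\rho):=\bar h_s(x)-\rho x-s\chi\ \ge\ s\,(\rho-\rho(s,x))^2.\label{Delta}\ee

The state of the process is the height function. It has a {\it valley} at $x$ if $(\eta_x,\eta_{x+1})=(0,1)$, and then $h^x=h+\one_x$ has a {\it peak} at $x$. In this case we call $e=(h,x)$ an {\it edge} and put
\[\nabla_ew=\nabla_xw(h)=w(h^x)-w(h).\]
If there is no valley at $x$ then $\nabla_xw(h)=0$. For an interval $B$, the {\it $B$-class} of $h$ consists of the height functions obtained from it by exchanges within $B$. Averaging over the class is denoted by $\Pi_B$.

Let $L$ be the generator of the lattice gas. The generator of TASEP is $L^0=\sum_x\nabla_x$, and $\P^0,\E^0$ refer to TASEP. The first proposition is a form of the sector condition of \cite{Va}, on which \cite{QV,QS} also rest.

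\medskip
\noi{\bf Proposition 1}. We have $V:=L-L^0=\sum_xV_x$, where $V_x$ is the translate by $x$ of a matrix that acts within the $B$-classes, for a fixed interval $B$, and has zero row and column sums.

\noi{\bf Proof}. Write $L-L^0=\sum M_x$, where $M_x$ contains the exchanges whose left endpoint is $x$. The column sums of $M_0$ form a local function $g$ of mean zero. By (H2) the translates $g_x$ satisfy $\sum_x\int g_xF\,d\pi_{1/2}=0$ for all local $F$. So the Walsh coefficients of $g$ sum to zero over each family of translates, and therefore $g=G_0-G_1$, where $G_x$ is the translate of a local function $G$. By (H3) the operator $M_0$ produces no mean displacement. Hence
\[0=\int g\sum_yy\,(\eta_y-\rho)\,d\pi_\rho=-\int G\sum_y(\eta_y-\rho)\,d\pi_\rho=-\chi\,\frac d{d\rho}\int G\,d\pi_\rho.\]
After subtracting a constant, $G$ has mean zero under every $\pi_\rho$. So $\Pi_{B'}G=0$ for an interval $B'$ containing its support. The operator $K_0w=\Pi_{B'}(Gw)$ has row sums zero and column sums $G$. We take $V_0=M_0-K_0+K_1$, where $K_1$ is the translate of $K_0$.\qed

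Let $\nu$ be the initial law of $\eta$. On height functions define the infinite measures
\[m=e^{(\mu(\rho_+)-\mu(\rho_-))\,h(0)}\ (\hbox{counting measure for }h(0))\otimes\nu,\qquad m_s=e^{-(\rho_+-\rho_-)s}\,m.\]
Every exchange preserves $m$, so $m$ is uniform on each class.\footnote{This measure also lies behind the exact exponential moment for two-sided boundary data used in \cite{EJS}.} For a set $A$ of pairs $(h,x)$ we put
\[D_s(w;A)=\sum_x\int\one_A(h,x)\,(\nabla_xw)^2\,dm_s.\]
We omit $A$ when it contains all pairs, and we omit $s$ when $w$ depends on time. If only the bonds inside $B$ are counted we write $D^B$. The Poincar\'e and logarithmic Sobolev inequalities for symmetric exclusion \cite{LY} say that
\be\int(w-\Pi_Bw)^2\,dm_s+\int w^2\log\frac{w^2}{\Pi_Bw^2}\,dm_s\le C\,|B|^2\,D_s^B(w).\label{LSI}\ee

Write $e\sim e'$ if the two edges lie in one of the classes on which some $V_x$ acts. Each edge is related to a bounded number of others. Proposition 1 gives
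\be\Big|\int w\,Vw'\,dm_s\Big|\le C\int\sum_{e\sim e'}|\nabla_ew|\,|\nabla_{e'}w'|\,dm_s.\label{sector}\ee
Here $e'=(h',x')$, we sum over $x'$ and $e$, and we integrate over $h'$.

Let $\tL$ be the generator with the reversed rates $\tilde q_{x,y}(\eta)=q_{x,y}(\eta^{x,y})$, and let $\tP_s$ be its semigroup. Thus $\tL^0$ lowers each peak at rate one, and $\tL=\tL^0+V^*$. In $L^2(m)$ the adjoint of $L^0$ is $\tL^0-(\rho_+-\rho_-)$, because the number of peaks minus the number of valleys in a long interval is a telescoping sum of the $\eta_x-\eta_{x+1}$. So the adjoint of $L$ is $\tL-(\rho_+-\rho_-)$.\footnote{Let $\cT$ consist of the sums $\sum_kw_k$ in which $w_k$ depends on the heights in $[-k,k]$, vanishes for $|h(0)|>k$, and has sup norm decaying faster than any exponential of $k$. By the finite speed of propagation $\cT$ is preserved by all our generators and semigroups. Solutions of $\pl_sw=\tL w$ are always taken in $\cT$. They are integrated only against quasi-local functions of at most exponential growth in $h(0)$, and this justifies the summations by parts.} It follows that the law of $h_s$ is $v_s\,m_s$, where
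\[v_s=\tP_s\,\one_{\{h(0)=0\}},\qquad 0\le v_s\le1.\]
It also follows that if $\pl_sw=\tL w$ and $\Theta$ is smooth with $\Theta(0)=0$, then
\be\frac d{ds}\int\Theta(w)\,F\,dm_s=\int\Theta(w)\,(\pl_s+L)F\,dm_s-\int\big[\tL\Theta(w)-\Theta'(w)\tL w\big]F\,dm_s.\label{ddt}\ee
When $\Theta(w)=w^2$ the bracket is $\sum\tilde q_{x,y}\,(w(h^{x,y})-w(h))^2$. By (H1) its integral is comparable with $D(w)$.

We shall use two functionals of the height,
\[U_t=\int_{I_0}\hh_t(\xi t)\,d\mu,\qquad W_t=\int_{I_0}\hh_t(\xi t)^+\,d\mu\ \ge\ U_t^+.\]

\noi{\bf Proposition 2}. For $t\ge1$ there is a product measure $\nu_t$, under which all increments of $\hh_t$ have mean $O(1)$, such that for every real $K$ and every event $E$ depending only on $\eta(t)$,
\be\P(E,\ U_t\le K)\le C\,e^K\,\nu_t(E).\label{gibbs}\ee
Moreover $\int e^{-2U_t^+}dm_t\le C$.

\noi{\bf Proof}. Write $U_t=\sum_xb_x\,h(x)-t\int\rho^2d\mu$, where $0\le b_x\le C/t$. Let $\nu_t$ have chemical potential $\mu(\rho_-)+\sum_{y<x}b_y$ at $x$. Its density is $\rho(t,x)+O(1/t)$, and it is $\rho_\pm$ away from the fan. Summation by parts gives
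\[\log\frac{d\nu_t}{d\nu}=(\mu(\rho_+)-\mu(\rho_-))\,h(0)-\sum_xb_x\,h(x)+t\int\xi\rho\,d\mu+O(1).\]
Since $\rho^2-\xi\rho=\chi$, the measure $m_t$ has density $e^{U_t+O(1)}$ with respect to the product of counting measure and $\nu_t$. For fixed $\eta$ the values of $U_t$ form an arithmetic progression with a fixed step. Both statements follow on summing over it, the first because $v_t\le1$.\qed

The rest of this section concerns TASEP. We construct it from independent Poisson processes of marks, one for each $x$. A mark at $x$ replaces $h(x)$ by $\min(h(x-1)+1,\,h(x+1))$. Consider nearest neighbor space-time paths that avoid the marks, and let the cost of a path be its number of steps to the right. If $d(z,s;y,t)$ is the least cost from $(z,s)$ to $(y,t)$, then, as in \cite{Se},
\be h_t(y)=\min_z\,[\,h_s(z)+d(z,s;y,t)\,].\label{var}\ee
In particular $d(0,0;\cdot,t)$ is the height for the fully packed step. We use the following known results. In the first two $\rho$ ranges over a compact subset of $(0,1)$ and $t\ge1$.

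\medskip
\noi(T1) For fixed $M$ and $0\le r\le Mt$ we have $\P^0(d(0,0;\xi t,t)\ge\rho^2t+r)\le Ce^{-cr^3/t}$. (See \cite{Jo,LR}.)

\noi(T2) If the initial law is $\pi_\rho$ then $\P^0(h_t(\xi t)\le\rho^2t-r)\le Ce^{-cr^{3/2}/t^{1/2}}$ for $r\ge0$. (See \cite{EJS,LS}.)

\noi(T3) For fixed $\rho$ and $z=2\chi^{1/3}t^{2/3}u$, the process
\[[\rho^2t+\rho z-d(0,0;\xi t+z,t)]\,/\,\chi^{2/3}t^{1/3}\]
converges in law, locally uniformly in $u$, to $\cA(u)-u^2$. On bounded intervals the increments of the limit are absolutely continuous with respect to Brownian motion of variance two. (See \cite{DV,ACH} and \cite{CH}.)

\noi(T4) For TASEP with our initial condition and fixed $\rho\in(\rho_-,\rho_+)$, the finite-dimensional distributions of $X_t(\rho,\cdot)$ converge to those of $\cA$. (See \cite{BC,CFP}.)

\medskip
A path that follows a straight line and steps around the marks shows also that $d(0,0;\xi t,t)$ is at most a constant times $t+1$ plus a Poisson variable of mean $O(t)$. This covers the range $r>Mt$ in (T1).

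\medskip
\noi{\bf Proposition 3}. Let $\rho$ lie in a compact subset of $(0,1)$.

\noi(a) For $0\le s,r\le t$ and any $y$, each of the events
\[d(y-\xi(t-s),s;y,t)\ge\rho^2(t-s)+r,\qquad\min_z[\rho z+d(z,s;y,t)]\le\rho y+\chi\,(t-s)-r\]
has probability at most $Ce^{-cr^{3/2}/t^{1/2}}$.

\noi(b) Let $1\le K\le\ka$. Except with probability $Ce^{-cK^3}$, every path from a point $(z,0)$ to $(\xi t,t)$ that does not stay in the tube $|x-\xi s|\le Kt^{2/3}$ has cost greater than $d(0,0;\xi t,t)-\rho z$.

\noi{\bf Proof}. The first bound in (a) follows from (T1) and the remark after (T4). For the second take an independent Bernoulli initial height that agrees with $\rho z$ at $z=y-\xi(t-s)$. With probability at least $1/2$ it is at most $\rho z+O(1)$ at a minimizing point. Now use (\ref{var}) and (T2).

For (b) we may suppose that $K$ is large. Let $\rho'=\rho-\ep K/\ka$ with $\ep$ a small constant, and let $r=\ep K^2\ka/10$. We claim that, except with probability $Ce^{-cK^3}$, every point $(x,s)$ of the right side of the tube satisfies
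\[\min_z[\rho z+d(z,0;x,s)]\ge\rho x+s\chi-r,\qquad d(x,s;\xi t,t)\ge\rho'(\xi t-x)+(t-s)\chi(\rho')-r.\]
Stop at the first time that the first inequality fails, and continue the path along the side of the tube to time $t$. By the strong Markov property and the first bound in (a), with probability at least $1/2$ this produces the second event in (a), with $r/2$ in place of $r$, at the top corner of the tube. The second inequality is treated in the same way, with time running backward and the path continued in the direction $\xi(\rho')$.

If we add the two inequalities we see that $\rho z$ plus the cost of a path through $(x,s)$ is at least $\rho^2t+(\ep-\ep^2)K^2\ka-2r>\rho^2t+r$. The left side of the tube is similar, and (a) bounds $d(0,0;\xi t,t)$.\qed

\noi{\bf Proposition 4}. Suppose that for $\rho\in I_0$ and $K=1,2,4,\ldots$ we have events $E_{\rho,K}$ of probability at most $Ce^{-cK^3}$. Suppose that for each $K$ any family of them whose indices $\rho$ are $CK/\ka$ apart is independent. Then for every $\beta>0$,
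\[\log\E\exp\Big(\beta\ka\sum_{K\ge K_0}K\int_{I_0}\one_{E_{\rho,K}}\,d\rho\Big)\le\ep_\beta(K_0)\,\ka,\]
where $\ep_\beta(K_0)$ is finite and tends to zero as $K_0\to\iy$.

\noi{\bf Proof}. The quantity $\ka\int\one_{E_{\rho,K}}d\rho$ is an average, over the translates of a grid, of $CK$ times a sum of $O(\ka)$ independent indicators. By Jensen's inequality the logarithm of its exponential moment of order $\la$ is at most $C\ka\,e^{C\la K-cK^3}$. We apply H\"older's inequality with exponents proportional to $K^{1/2}$, so that $\la=O(K^{3/2})$.\qed

\noi{\bf Proposition 5}. For every $\beta>0$, for $0\le s\le t/2$ and for any $h_s$,
\[\log\E^0\big[e^{\beta W_t}\,\big|\,h_s\big]\le\beta\,W_s+C_\beta\,\ka.\]

\noi{\bf Proof}. Divide $[s,t]$ into intervals $[t_1,t_2]$ with $2\le t_2/t_1\le4$, and possibly one of bounded length. For each of them set
\[Y(\rho)=\big(d(\xi t_1,t_1;\xi t_2,t_2)-\rho^2(t_2-t_1)\big)^+.\]
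By (\ref{var}), $W_t-W_s$ is at most $O(1)$ plus the sum of the independent variables $\int Yd\mu$. So it is enough to bound the logarithm of every exponential moment of $\int Yd\mu$ by a constant times $\ka_2=t_2^{1/3}$.

For large $M$ the part $(Y-Mt_2)^+$ is handled by Jensen's inequality and the Poisson bound. The rest is at most $\ka_2(1+\sum_KK\one_{\{Y\ge K\ka_2\}})$, where the sum is over powers of two with $K\ka_2\le Mt_2$. For $K\le c\ka_2$ we enlarge the event $\{Y\ge K\ka_2\}$ by allowing only the paths in the tube of Proposition 3. Its probability is still at most $Ce^{-cK^3}$, by that proposition and (T1), and the tubes are disjoint when the $\rho$ are $CK/\ka_2$ apart. For larger $K$ the hypothesis of independence is empty. So Proposition 4 applies.\qed

Finally we describe the solutions of the backward equation that we shall use. Let $I\subset I_0$ be an interval. Let $\Phi$ be a monotone function of the heights $h(y)$ with $y$ within distance one of $t\,\xi(I)$, and suppose that it is $C/t$-Lipschitz in each of them and that $|\Phi|\le Ct^b$. Put
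\be\ph(s,h)=\log\E^0\big[e^{\Phi(h_t)}\,\big|\,h_s=h\big].\label{phi}\ee
Let $r=t^{b'}$, where $b'<1$ and $0<b<(3b'-1)/2$. Let $C_0$ be a large constant. We say that $h$ is {\it good} at time $s$ if
\be|h(z)-\bar h_s(z)|\le r+\textstyle\frac12\,\Delta_s(z,\rho)\qquad\hbox{for }\rho\in I,\ |z|\le2C_0t.\label{good}\ee

\noi{\bf Proposition 6}. For all $h$ we have $\sum_x|\nabla_x\ph|\le C$, and $|\nabla_x\ph|\le e^{-|x|}$ when $|x|\ge C_0t$. If $r\le s\le t$ and $h$ is good, then for every interval $J$ of length at most $\sqrt{rs}$,
\[\sum_{x\in J}|\nabla_x\ph|\le C\,a,\qquad\hbox{where } a=\sqrt{r/s}.\]

\noi{\bf Proof}. If we replace $h$ by $h^x$ and keep the marks, then $h_t(y)$ increases by one when $x$ is the only minimizer in (\ref{var}), and otherwise it does not change. So the resulting changes $\dl_x\Phi$ of $\Phi(h_t)$ satisfy $\sum_x|\dl_x\Phi|\le C$. Therefore
\be|\nabla_x\ph|\asymp\E^0\big[e^\Phi\,|\dl_x\Phi|\big]\,\big/\,\E^0\big[e^\Phi\big].\label{grad}\ee
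This and the finite speed of propagation give the first two statements.

Let $\cG$ be the event that neither event of Proposition 3(a) occurs for any of the relevant points $y=\xi t$. By the condition on $b$, its complement makes a negligible contribution to (\ref{grad}). On $\cG$, the choice $z=\xi s$ in (\ref{var}) gives $h_t(y)\le\rho^2t+2r$. Hence a minimizer $z$ with $|z|\le2C_0t$ satisfies $h(z)-\rho z-s\chi\le3r$. By (\ref{good}) and (\ref{Delta}), $|\rho-\rho(s,z)|\le Ca$. So
\be\hbox{on $\cG$ at most $Cat$ of the points $y$ have a minimizer in $J\cap[-2C_0t,2C_0t]$.}\label{share}\ee
The last statement follows.\qed

\begin{center}{\bf III. Proof of Theorem 1}\end{center}

Proposition 6 is useful only for heights that are already close to $\bar h$. So we start with a rough estimate, which is an $L^2$ form of Yau's relative entropy argument \cite{Ya}.

\medskip
\noi{\bf Lemma 1}. For $1\le s\le t$ and $t^{0.89}\le r\le t$,
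\[\P\Big(\max_{|y|\le2C_0t}|\hh_s(y)|>r\Big)\le e^{-cr^2/t}.\]

\noi{\bf Proof}. We use (\ref{ddt}) with $\Theta(v)=v^2$ and $F=e^{4U_s}$. Let $j(x)=Lh(x)$ be the instantaneous current. Then
\[F^{-1}(\pl_s+L)F=4\int_{I_0}f_\rho\,d\mu+O(1/s),\qquad f_\rho=j(\xi s)+\xi\,\eta_{\lceil\xi s\rceil}-\rho^2.\]
By (H3) the mean of $f_\rho$ under $\pi_{\rho'}$ is $-(\rho-\rho')^2\le0$. So if $B$ is an interval of length $\ell$ centered at $\xi s$, we have $\Pi_Bf_\rho\le C/\ell$. Put $w=v\sqrt F$ and take norms in $L^2(m_s)$. By (\ref{LSI}),
\[\int(f_\rho-\Pi_Bf_\rho)\,w^2\,dm_s\le C\,\|w\|\,\|w-\Pi_Bw\|\le C\,\ell\,\|w\|\,D^B(w)^{1/2}.\]
The integral of the right side with respect to $\rho$ is at most $C(\ell^3/s)^{1/2}\|w\|\,D(w)^{1/2}$. Also $D(w)$ is at most $C\|w\|^2/s$ plus a constant times the last integral in (\ref{ddt}). Thus
\[\frac d{ds}\|w\|^2\le C\,(\ell^{-1}+\ell^3/s)\,\|w\|^2.\]
With $\ell=s^{1/4}$ we obtain $\int v_s^2\,e^{4U_s}dm_s\le e^{Cs^{3/4}}$. Schwarz's inequality and the last statement of Proposition 2 now give $\E[e^{U_s};\,U_s>0]\le e^{Cs^{3/4}}$.

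Take $K=\ep r^2/t$ with $\ep$ a small constant. By the bound just proved and (\ref{gibbs}), we have $|U_s|\le K$ except with probability $e^{-K/2}$. By (\ref{gibbs}) and Hoeffding's inequality, the oscillation of $\hh_s$ on $[-2C_0t,2C_0t]$ is then at most $r/2$, except with probability $e^{-cr^2/t}$. These two facts give the lemma.\qed

\noi{\bf Lemma 2}. Let $s_0=t^{0.99}$. For all $K\ge0$,
\[\P(W_t>3K+C\ka)\le\P(W_{s_0}>K)+e^{-K}+e^{-t^{3/4}}.\]

\noi{\bf Proof}. Let $\alpha$ be a small constant, to be chosen. In (\ref{phi}) take
\[\Phi=4\alpha^{-1}\min(W_t,\,t^{0.9}),\qquad I=I_0,\qquad r=t^{0.97},\]
and put $\phi=\alpha\ph$. Then $0\le\nabla_x\phi\le C$ with $C$ independent of $\alpha$. For $s\ge s_0$ and good $h$, Proposition 6 gives $\nabla_x\phi=O(t^{-0.01})$. Since $(\pl_s+L^0)e^\ph=0$,
\be(\pl_s+L^0)\,e^\phi=-e^\phi\sum_x\big[\alpha(e^{\nabla_x\phi/\alpha}-1)-(e^{\nabla_x\phi}-1)\big]\le-\frac{1-\alpha}{2\alpha}\,e^\phi\sum_x(\nabla_x\phi)^2.\label{gain}\ee

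Let $w$ solve $\pl_sw=\tL w$ with $w_{s_0}=v_{s_0}\one_{\{W_{s_0}\le K\}}$, so that $0\le w\le v\le1$. We apply (\ref{ddt}) to $\int w^2e^\phi dm_s$. The one term that is not negative is $\int w^2\,Ve^\phi dm_s$, and we estimate it by (\ref{sector}).

If $h'$ is not good then both ends of $e$ have $\max|\hh_s|>r/2$. By Lemma 1 these edges contribute at most $t^C\exp(4t^{0.9}-ct^{0.94})$, apart from the negligible terms with $|x'|\ge C_0t$. For the other edges we use
\[|\nabla_ew^2|\le2\,|\nabla_ew|\,\Big(w(h')+\sum_{e''\sim e'}|\nabla_{e''}w|\Big).\]
So for any $\ep>0$ they contribute at most
\[(\ep+o(1))\sum_x\int e^\phi(\nabla_xw)^2\,dm_s+C\ep^{-1}\sum_x\int w^2e^\phi(\nabla_x\phi)^2\,dm_s,\]
with $C$ independent of $\alpha$. We choose $\ep$ so that the first term is absorbed by the last integral in (\ref{ddt}). Then we choose $\alpha$ so that the second is absorbed by (\ref{gain}).

Thus $\int w^2e^\phi dm_s$ increases by at most a negligible amount on $[s_0,t]$. At time $s_0$ it is at most $e^{4K+C\ka}$, by Proposition 5. At time $t$, Schwarz's inequality and Proposition 2 give
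\[\int_{W_t\le t^{0.9}}w_t\,e^{W_t}\,dm_t\le e^{2K+C\ka}.\]
Now $w_tm_t$ is the law of $h_t$ restricted to the event $W_{s_0}\le K$. The lemma follows from Markov's inequality, and from Lemma 1 for the event $W_t>t^{0.9}$.\qed

\noi{\bf Proof of Theorem 1}. Let $t_i=t^{0.99^i}$ and let $k$ be the least integer with $0.99^k\le1/3$. By Lemma 1 we have $W_{t_k}\le\ka$ except with probability $e^{-t^c}$. Applying Lemma 2 $k$ times we find that $W_t\le C\ka$, with an exception of the same kind. By (\ref{gibbs}), $\P(U_t\le-\ka)\le Ce^{-\ka}$. Since $\int|\hh_t(\xi t)|\,d\mu=2W_t-U_t$, the theorem follows.\qed

We record two consequences for use in the next section.

\medskip
\noi{\bf Lemma 3}. (a) We have $\int_0^tD(\sqrt{v_s})\,ds\le C\ka$.

\noi(b) Fix $\dl>0$ and let $\dl t\le s\le t$. Except with negligible probability, $|\hh_s|\le Ct^{5/9}$ in the fan and
\be|\hh_s(y)-\hh_s(y')|\le C\sqrt{\ka\,|y-y'|}\qquad\hbox{for }|y|,|y'|\le2C_0t.\label{holder}\ee

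\noi{\bf Proof}. We apply (\ref{ddt}) with $F=1$ and $\Theta(v)=(v+\ep)\log(v+\ep)-\ep\log\ep$, and let $\ep\to0$. Since $y\log(y/x)-y+x\ge(\sqrt y-\sqrt x)^2$, we get
\[c\int_0^tD(\sqrt{v_s})\,ds\le-\E\log v_t(h_t).\]
By Jensen's inequality and Proposition 2 the right side is at most $2\,\E U_t^++C$. This is $O(\ka)$ by Theorem 1 and the trivial bound $\E U_t^2\le Ct^2$.

Inequality (\ref{holder}) follows from Theorem 1, (\ref{gibbs}) and Hoeffding's inequality. If $|\hh_s(y)|=M$ at a point of the fan, then $|\hh_s|\ge M/2$ on a part of the fan of length $c\min(M^2/\ka,\,t)$. So Theorem 1 gives $M^3\le C\ka^2t$.\qed

\begin{center}{\bf IV. Proof of Theorem 2}\end{center}

The first four lemmas of this section show that the gradient of any solution of $\pl_sw=\tL w$ avoids certain sets. They make no use of the initial condition.

A {\it valley set} is a translation invariant set $A$ of pairs $(h,x)$ whose indicator is an increasing function of finitely many of the differences $h(y)-h(x)$. Let $A^K$ consist of the pairs $(h,x)$ such that $(h',x')\in A$ whenever $|x'-x|\le K$ and
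\[h'(y)-h'(x')\ge h(y)-h(x)-K\,(1+|y-x|)^{1/4}\qquad\hbox{for all }y.\]
This is again a valley set. So is the intersection of two valley sets. We fix a finite measure $\varpi$ on $I_0$, which will be chosen later, and define the {\it defect} of $A$ to be
\[\int\pi_\rho\big((h,0)\notin A\big)\,\varpi(d\rho).\]

\noi{\bf Lemma 4}. Given $K$ and $\dl>0$ there is a $\dl'>0$ such that $A^K$ has defect at most $\dl$ whenever the valley set $A$ has defect at most $\dl'$.

\noi{\bf Proof}. If we increase $K$ and use a union bound, it is enough to consider $x'=x=0$ and $h(0)=0$. Let $\eta$ have law $\pi_\rho$. Independently for each $y$, with probability $\min(1,(M/|y|)^{2/3})$, empty the site $y$ if $y>0$ and fill it if $y\le0$. Let $h''$ be the resulting height, with $h''(0)=0$.

On $[-M,M]$ it is the lowest height function that vanishes at zero. If $M$ is large then, with probability close to one, $h''(y)\le h(y)-K(1+|y|)^{1/4}$ for all $|y|\ge M$. On this event $(h'',0)\in A$ implies $(h,0)\in A^K$. The probabilities we used are square summable, so the law of $h''$ has a density that is bounded in $L^2(\pi_\rho)$, uniformly for $\rho\in I_0$. Schwarz's inequality completes the proof.\qed

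For $0\le\theta\le1$ let $\tL_\theta=\tL^0+\theta V^*$. This is the reversed generator of a lattice gas that satisfies (H1)--(H3) uniformly in $\theta$. A solution of $\pl_sw=\tL_\theta w$ will be called a {\it $\theta$-solution}. Suppose that $w$ is a $\theta$-solution and $w'$ is a $\theta'$-solution on some interval, and that they agree at its left end. Differentiating $\int(w-w')^2dm_s$ and using (\ref{sector}), we get
\be\int D(w_s-w'_s)\,ds\le C\,(\theta-\theta')^2\int D(w_s)\,ds,\label{energy}\ee
where $C$ does not depend on the length of the interval.

\medskip
\noi{\bf Lemma 5}. For every $\theta$-solution, every valley set $A$ and $0\le s\le3\tau$,
\[D(w_s;A^K)\le C_\tau\,D(w_0;A)+\ep_\tau(K)\,D(w_0),\]
where $\ep_\tau(K)\to0$ as $K\to\iy$. If $w\ge0$ then also $D(\sqrt{w_s})\le C_\tau\,D(\sqrt{w_0})$.

\noi{\bf Proof}. Construct the process with generator $\tL_\theta$ from Poisson clocks of constant rate, each ring being accepted with the appropriate probability. Run it for time $s$ from $h$ and from $h^x$ with the same randomness, and call the results $g$ and $g'$. Then
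\[(\nabla_xw_s)^2\le\E\,(w_0(g')-w_0(g))^2,\qquad(\nabla_x\sqrt{w_s})^2\le\E\,\big(\sqrt{w_0(g')}-\sqrt{w_0(g)}\big)^2.\]
The heights $g,g'$ lie in one $[x-R,x+R]$-class, where $R$ is the range of influence of $x$ as determined by the clocks. So the first square is at most $C^R$ times the sum of $(\nabla_ew_0)^2$ over the edges of this class, and there are at most $C^R$ of these. The same holds for the second square.

Now integrate over $h$ with respect to $m_s$. Then $g$ is distributed according to $m_0$. Given $g$, the trajectory read backward is that of a lattice gas with bounded rates, and given the trajectory the rejected rings form a Poisson process of bounded rate. So, given $g$, the set of all rings is dominated by a Poisson process of constant rate. In particular the conditional tail of $R$ decays faster than any exponential. This gives the second statement.

For the first, consider the event that $R\le K/10$ and that for each $y$ at most $(K/10)(1+|y-x|)^{1/4}$ rings could affect the height at $y$. The conditional probability of its complement tends to zero as $K\to\iy$. On the event, if $(h,x)\in A^K$ then all the edges of the class belong to $A$.\qed

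Next we consider $\theta=0$. Define
\[Q_s(h,x)=\sum_y\P^0\big(x\hbox{ is the only maximizer of }z\mapsto h(z)-d(y,0;z,s)\big).\]
This is a decreasing function of the differences $h(z)-h(x)$, and by the finite speed of propagation it is continuous in $\eta$.

\medskip
\noi{\bf Lemma 6}. (a) If $Q_s(h^x,x)\le\ep^2$ for all edges $(h,x)\in A$, then every $0$-solution satisfies $D(w_s;A)\le\ep^2D(w_0)$.

\noi(b) For each $\rho\in(0,1)$ we have $Q_s(h,0)\to0$ in $\pi_\rho$-probability as $s\to\iy$.\footnote{This is related to the slow approach to Bernoulli measure of the profile seen from a second class particle \cite{DJLS}.}

\noi{\bf Proof}. For a peak of $g$ at $x$ put $\omega(g,x)=w(g)-w(g-\one_x)$. Lowering this peak leaves the other peaks in place, and it may create new ones at $x\pm1$, which we call its children. A direct computation gives
\[\tL^0w(g)-\tL^0w(g-\one_x)=\sum_{{\rm peaks}\ y\ne x}[\omega(g-\one_y,x)-\omega(g,x)]+\sum_{{\rm children}\ y}\omega(g-\one_x,y)-\omega(g,x).\]
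The right side is the generator of the mean of a branching system. So if $g_s$ is the $\tL^0$-process started from $g$, and $N_x$ is the set of its peaks at time $s$ that descend from $x$, then
\[\omega_s(g,x)=\E\sum_{y\in N_x}\omega_0(g_s,y).\]
Taking for $w$ the sum of the heights over a long interval, we see that $\E|N_x|$ is the expected area between the processes started from $g$ and from $g-\one_x$. The analogue of (\ref{var}) for $\tL^0$, with the marks read backward, is $g_s(y)=\max_z[g(z)-d(y,0;z,s)]$. Hence $\E|N_x|=Q_s(g,x)$, and by Schwarz's inequality
\[\omega_s(g,x)^2\le Q_s(g,x)\ \E\sum_{y\in N_x}\omega_0(g_s,y)^2.\]
The sets $N_x$ are disjoint. Summing over $x$ and integrating gives (a).

For (b), let $h$ have law $\pi_\rho$, independently of the marks, and let $Z$ be the leftmost maximizer of $h(z)-d(0,0;z,s)$. By translation invariance, $Q_s(h,0)\,\pi_\rho$ is at most the law of $h(Z+\cdot)-h(Z)$. The variables $(Z-\xi s)/s^{2/3}$ are tight. This follows from the second bound of Proposition 3(a) at the densities $\rho\pm Ks^{-1/3}$, since the law of $d$ is invariant under rotation of space-time by $180^\circ$. So by (T3) the centered and rescaled path $h(Z+\cdot)-h(Z)$ converges in law to $B(\zeta+\cdot)-B(\zeta)$. Here $B$ is a Brownian motion of variance two, independent of $\cA$, and $\zeta$ is the maximizer of $B(u)+\cA(u)-u^2$.

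This limit is singular with respect to the law of $B$. To see this we may, by (T3), work on a bounded interval with $\cA(u)-u^2$ replaced by an independent copy $B'$ of $B$. To the right of its maximum, $B+B'$ is locally absolutely continuous with respect to a negative multiple of a three-dimensional Bessel process, and $B-B'$ is independent of it. By the ergodic theorem for Brownian scaling,
\[\frac1k\sum_{j\le k}2^{j/2}\,\big(B(\zeta+2^{-j})-B(\zeta)\big)\]
tends almost surely to a negative constant. With $0$ in place of $\zeta$ it tends to zero.

The measure $\min(Q_s,1)\,\pi_\rho$ is therefore dominated by two measures whose scaling limits are mutually singular. So its total mass tends to zero.\qed

The next lemma is the main one. It carries the conclusion of Lemma 6 from TASEP to every $\theta$.

\medskip
\noi{\bf Lemma 7}. Let $\theta\in[0,1]$ and $\ep>0$. For every $\dl>0$ there are a $\tau$ and a valley set $A$ of defect at most $\dl$ such that all $\theta$-solutions satisfy
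\be\int_\tau^{2\tau}D(w_s;A)\,ds\le\ep^2\int_0^{3\tau}D(w_s)\,ds.\label{avoid}\ee

\noi{\bf Proof}. Call this statement $S(\theta,\ep)$. The inequality is unaffected by a translation of time. Clearly $S(\theta,1)$ always holds.

We first prove $S(0,\ep)$. By Lemma 6(b) and dominated convergence, the open increasing set $\{Q_\tau<\ep^2\}$ has small defect when $\tau$ is large. By compactness it is an increasing union of valley sets, so it contains a valley set $A_0$ of small defect. We take $A=A_0^K$ with $K=1$, and use Lemmas 4 and 6(a).

Now suppose that $S(\theta,\ep_1)$ holds for all $\ep_1$ and that $S(\theta',\ep)$ holds. We shall deduce $S(\theta',\ep/2)$, provided that $|\theta-\theta'|$ is less than a constant which depends only on the rates. This gives $S(\theta',\ep)$ for all $\ep$, and we reach every $\theta$ in finitely many steps.

Let $\dl$ be given, and take $\tau$ and $A$ from $S(\theta',\ep)$ with defect at most $\dl/2$. Let $K$ be large and $\ep_1$ small. Take $\tau_1$ and $A_1$ from $S(\theta,\ep_1)$, with defect so small that $A_1^K$ has defect at most $\dl/2$. Put
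\[A'=A\cap A_1^K,\qquad T=3(\tau+\tau_1).\]

Let $w$ be a $\theta'$-solution on $[0,3T]$ and put $N=\int_0^{3T}D(w_s)\,ds$. Let $\bar w$ be the $\theta$-solution with the same initial value. By (\ref{energy}) and the choice of $A_1$,
\[\int_0^{3T}D(w_s-\bar w_s)\,ds\le C(\theta-\theta')^2N,\qquad\int_{T-2\tau}^{2T}D(\bar w_s;A_1)\,ds\le C\ep_1^2\,N.\]
For $T-2\tau\le u\le2T-\tau$ let $w^u$ be the $\theta'$-solution that equals $\bar w_u$ at time $u$. We write $w=(w-w^u)+w^u$. The first summand is a $\theta'$-solution, and we apply (\ref{avoid}) to it and then (\ref{energy}) to $\bar w-w^u$. To the second we apply Lemma 5. The result is
\begin{align*}\int_{u+\tau}^{u+2\tau}D(w_s;A')\,ds\le{}&C\ep^2\int_u^{u+3\tau}\big[D(w_s-\bar w_s)+(\theta-\theta')^2D(\bar w_s)\big]\,ds\\
&+2\tau\,\big[C_\tau\,D(\bar w_u;A_1)+\ep_\tau(K)\,D(\bar w_u)\big].\end{align*}
We integrate over $u$ and divide by $\tau$. This gives
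\[\int_T^{2T}D(w_s;A')\,ds\le C\,\big[\ep^2(\theta-\theta')^2+C_\tau\,\ep_1^2+\ep_\tau(K)\big]\,N,\]
where $C$ depends only on the rates. Since $K$ and $\ep_1$ were chosen after $\tau$, the right side can be made at most $\ep^2N/4$ when $C(\theta-\theta')^2\le1/8$.\qed

We now choose the terminal function. Fix $u_1,\ldots,u_n$ and a function of the form
\be\psi(y_1,\ldots,y_n)=\prod_i\big(1+e^{M(y_i-s_i)}\big)^{-1},\qquad M>0.\label{psi}\ee
Its partial derivatives are negative, and the logarithms of their absolute values are Lipschitz. Fix compact intervals $I'$ and $I$, with $I'$ in the interior of $I$ and $I$ in the interior of $I_0$. Let $S$ be a measurable subset of $I'$, which may depend on $t$. For fixed $\beta\ne0$ put
\[\Psi=\int_S\psi\big(X_t(\rho,u_1),\ldots,X_t(\rho,u_n)\big)\,d\rho,\qquad\Phi=\beta\,\ka\,\Psi,\]
and define $\ph$ by (\ref{phi}). Proposition 6 applies with $b=1/3$ and $r=t^{0.57}$. Since $(\pl_s+L^0)e^\ph=0$ we have
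\be\E\,\Phi(h_t)-\E\,\ph(0,h_0)=\int_0^t\Big[\int v_s\,V\ph\,dm_s-\E\sum_x\big(e^{\nabla_x\ph}-1-\nabla_x\ph\big)\Big]\,ds.\label{compare}\ee

Put $\cE_s(A)=\sum_x\int\one_A\,v_s\,(\nabla_x\ph)^2dm_s$, and write $\cE_s$ when $A$ contains all pairs. For $w\ge0$ and $e\sim e'=(h',x')$ we have
\be|\nabla_ew|\le2\,|\nabla_e\sqrt w|\,\Big(\sqrt{w(h')}+\sum_{e''\sim e'}|\nabla_{e''}\sqrt w|\Big).\label{root}\ee
So in the bound (\ref{sector}) for $\int v_sV\ph\,dm_s$, the edges $e'$ in any set $A$ contribute at most
\be C\,D(\sqrt{v_s})^{1/2}\,\cE_s(A)^{1/2}+C\,D(\sqrt{v_s})\,\sup_A|\nabla\ph|.\label{schwarz}\ee
From this, (\ref{compare}) and Lemma 3(a) we get
\be\int_0^t\cE_s\,ds\le C\ka.\label{Ebound}\ee
Therefore the term with $V$ in (\ref{compare}) is $O(\ka)$. We must show that it is $o(\ka)$.

Fix $\dl>0$ and consider the times $\dl t\le s\le t$. Then $a=O(t^{-0.215})$ in Proposition 6. Call $h$ {\it typical} if it satisfies the conclusions of Lemma 3(b). Outside the fan $\Delta_s(z,\rho)\ge ct$ for $\rho\in I$. So every height within distance $\log^9t$ of a typical one is good. By Lemma 3 and Proposition 6, we may discard in what follows the sites with $|x|\ge C_0t$ and the classes that contain no typical height.

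Let $\varpi_t$ be the image under $(s,x,h)\mapsto\rho(s,x)$ of the measure
\[\ka^{-1}\,v_s\,(\nabla_x\ph)^2\,dm_s\,ds,\qquad\dl t\le s\le t.\]
By (\ref{Ebound}) these measures on $I_0$ have bounded mass.

\medskip
\noi{\bf Lemma 8}. There is a constant $C$ such that for each fixed valley set $A$,
\[\int_{\dl t}^t\cE_s(A^c)\,ds\le C\ka\int\pi_\rho\big((h,0)\notin A\big)\,\varpi_t(d\rho)+o(\ka).\]

\noi{\bf Proof}. Let $\ell$ be a power of two of the order of $\log^8t$. Let $B(x)$ be the union of the dyadic interval of length $\ell$ that contains $x$ and its two neighbors. Call $(h,x)$ {\it balanced} if the density of particles in $B(x)$ is within $2/\log t$ of $\rho(s,x)$.

We first dispose of the pairs that are not balanced. For a dyadic interval $J$ let $E_J$ be the event that the densities in its two halves differ by more than $\log^{-2}t$. If $h$ is typical then by (\ref{holder}) the density in an interval of length about $t^{0.35}$ near $x$ is $\rho(s,x)+O(t^{-c})$. So if $(h,x)$ is not balanced, $E_J$ occurs for some $J$ with $\ell\le|J|\le t^{0.35}$ whose distance from $x$ is at most $|J|$.

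In each $J$-class the event $E_J$ has probability at most $2e^{-2\la}$ under the uniform measure, where $\la=c|J|/\log^4t$. The entropy inequality and (\ref{LSI}) give
\[\P(E_J)\le\la^{-1}\big[C\,|J|^2\,D^J(\sqrt{v_s})+2e^{-\la}\big].\]
By Proposition 6 the sum of $(\nabla_x\ph)^2$ over the sites near $J$ is at most $Ca^2$. So, up to a negligible error, the pairs that are not balanced contribute to $\cE_s$ at most
\[C\,a^2\,t^{0.35}\log^4t\ D(\sqrt{v_s})=o(1)\,D(\sqrt{v_s}).\]

Next, let $\bar v=(\Pi_{B(x)}\sqrt{v_s})^2$. By (\ref{LSI}) we may replace $v_s$ by $\bar v$ in the term with index $x$, or $\bar v$ by $v_s$, at the cost of a factor two and a total error $Ca^2\ell^3D(\sqrt{v_s})$. In view of Lemma 3(a) it remains to estimate the uniform average of $\one_{A^c}(\nabla_x\ph)^2$ over a $B(x)$-class of good and balanced heights.

Fix an element $h^*$ of the class and let $h$ be any other. Run TASEP from both with the same marks. By (\ref{share}), on $\cG$ the results differ at no more than $Cat$ of the relevant sites, and by at most $3\ell$ at each of them. So the two values of $\Phi$ differ by $o(1)$, and the corresponding partial derivatives $\pl_y\Phi$ are comparable. Hence (\ref{grad}) shows that, up to constant factors and a negligible error, $|\nabla_x\ph(s,h)|$ is equal to
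\[p(h)=\frac{\E^0\big[e^{\Phi(h^*_t)}\sum_y|\pl_y\Phi(h^*_t)|\ \one\{x\hbox{ is the only minimizer of }h+d(\cdot,s;y,t)\}\big]}{\E^0\big[e^{\Phi(h_t^*)}\big]}.\]
This is an increasing function of $h(\cdot)-h(x)$. The paths $h(\cdot)-h(x)$ in the class are closed under pointwise maximum and minimum. So the FKG inequality \cite{FKG} gives
\[\Pi_{B(x)}\big(p^2\,\one_{A^c}\big)\le\Pi_{B(x)}\big(p^2\big)\ \Pi_{B(x)}\big(\one_{A^c}\big).\]
Since the class is balanced and $A$ is local, the last factor is $\pi_{\rho(s,x)}((h,0)\notin A)+o(1)$. We replace $\bar v$ by $v_s$ again and integrate over $s$.\qed

\noi{\bf Lemma 9}. We have $\int_0^t\big|\int v_s\,V\ph\,dm_s\big|\,ds=o(\ka)$.

\noi{\bf Proof}. By (\ref{schwarz}), (\ref{Ebound}) and Lemma 3(a), the times $s\le\dl t$ contribute at most $C\dl^{1/6}\ka$. So it suffices to treat $s\ge\dl t$ for fixed $\dl$. We pass to a subsequence along which $\varpi_t$ converges weakly, and we take the limit as the measure $\varpi$ in the definition of defect.

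Choose $K$ so that $e\in A$ whenever $e\sim e'\in A^K$. Given $\ep$, Lemmas 4 and 7 provide $\tau$ and $A$ such that (\ref{avoid}) holds for $\theta=1$ and $A^K$ has defect at most $\ep^2$. We use (\ref{sector}), in which we may suppose that $h'$ is good. By Lemma 8 and (\ref{schwarz}) the edges $e'\notin A^K$ contribute at most $C\ep\ka+o(\ka)$.

For the edges $e'\in A^K$ we want to use (\ref{avoid}). That inequality concerns $D(v)$, while our bound is for $D(\sqrt v)$. So we split $v$ according to its size. Let $\vartheta\ge0$ be smooth and supported in $[1/2,2]$, with $\sum_{j\in\Z}\vartheta(v/2^j)^2=1$ for $v>0$. Put $\Theta_j(v)=v\,\vartheta(v/2^j)^2$. By considering separately the cases where $v'/v$ is and is not in $[1/4,4]$, we see that both
\[\sum_j\big|\Theta_j(v')-\Theta_j(v)-\Theta_j'(v)(v'-v)\big|\quad\hbox{and}\quad\sum_j\Big(\sqrt{\Theta_j(v')}-\sqrt{\Theta_j(v)}\Big)^2\]
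are at most $C(\sqrt{v'}-\sqrt v)^2$.

For $u\le s\le u+3\tau$ let
\[w^j_s=\tP_{s-u}\,\Theta_j(v_u),\qquad z^j_s=\Theta_j(v_s)-w^j_s,\qquad N_u=\int_u^{u+3\tau}D(\sqrt{v_s})\,ds.\]
Then $v_s=\sum_jw_s^j$. The functions $z^j$ vanish at time $u$ and are $O(2^j)$, and the $L^1(m_s)$ norms of $(\pl_s-\tL)z^j$ have sum at most $CD(\sqrt{v_s})$. We obtain
\begin{gather}\sum_j\int|z^j_s|\,dm_s\le CN_u,\qquad\sum_j2^{-j}\int_u^{u+3\tau}D(w^j_s)\,ds\le CN_u,\label{split1}\\
\sum_jD\Big(\sqrt{w^j_s}\Big)\le C_\tau\,D(\sqrt{v_u}).\label{split2}\end{gather}
The first holds because $\tP$ is a contraction in $L^1$. The second follows on differentiating $\int(z^j)^2dm_s$. The third is the last statement of Lemma 5. The constants in (\ref{split1}) do not depend on $\tau$.

Let $u+\tau\le s\le u+2\tau$ and $e\sim e'=(h',x')\in A^K$. We bound $|\nabla_ev_s|$ by $\sum_j|\nabla_ew^j_s|$. The terms with $2^j\le2v_s(h')$ have sum at most
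\[2\sqrt{v_s(h')}\,\Big(\sum_j2^{-j}(\nabla_ew_s^j)^2\Big)^{1/2}.\]
Since $e\in A$, we see from (\ref{avoid}) and (\ref{split1}) that over this time interval these terms contribute at most
\[C\,\ep\,N_u^{1/2}\Big(\int_{u+\tau}^{u+2\tau}\cE_s\,ds\Big)^{1/2}.\]
(We put $\cE_s=0$ for $s>t$.) For the other $j$ we have $\Theta_j(v_s(h'))=0$, so $w_s^j(h')=|z_s^j(h')|$. We apply (\ref{root}) to $w^j$. By Proposition 6 both $\sup_x|\nabla_x\ph|$ and $\sum_x(\nabla_x\ph)^2$ are at most $Ca$. So by (\ref{split1}) and (\ref{split2}) these terms contribute at most
\[C_\tau\,\big(a\,N_u\,D(\sqrt{v_u})\big)^{1/2}+C_\tau\,a\,D(\sqrt{v_u}).\]

We integrate over $u$ and divide by $\tau$. By Lemma 3(a) and (\ref{Ebound}) the total is at most $C\ep\ka+C_\tau\sqrt a\,\ka$. Since $a\to0$ and $\ep$ was arbitrary, the lemma is proved.\qed

From Lemma 9, (\ref{compare}) and Jensen's inequality we have, for each fixed $\beta$,
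\be\beta\,\ka\,\E\,\Psi\le\log\E^0e^{\beta\ka\Psi}+o(\ka).\label{upper}\ee
The last lemma will allow us to replace the exponential moment by the mean.

\medskip
\noi{\bf Lemma 10}. For each $\ep>0$ there is a $c>0$ such that $\P^0(|\Psi-\E^0\Psi|>\ep)\le e^{-c\ka}$ for large $t$, uniformly in $S$.

\noi{\bf Proof}. We say that a statement holds {\it for most $\rho$} if, except with probability $e^{-c\ka}$, the set of $\rho\in I$ where it fails has measure at most $C\ep$. Here $c$ may depend on $\ep$ but $C$ may not. We shall choose a large $\la$, then a small $\dl$, then a large $K_1$. Put $s=\dl t$.

We claim that if $\dl$ is small then for most $\rho$
\be|\hh_s(\xi s)|\le\ep\ka,\qquad\min_z\,(h_s(z)-\rho z)\ge s\chi-2\ep\ka.\label{early}\ee
By Proposition 5 and (\ref{gibbs}), $W_s$ and $-U_s$ are at most $Cs^{1/3}$ except with probability $Ce^{-s^{1/3}}$. This gives the first inequality. For the second consider, for powers of two $K\le s^{1/3}$, the events
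\[\max_{|z-\xi s|\le2Ks^{2/3}}|\hh_s(z)-\hh_s(\xi s)|>c_0K^2s^{1/3}.\]
Under $\nu_s$ they satisfy the hypotheses of Proposition 4. We apply it with a large exponent and transfer the result to $\P^0$ by (\ref{gibbs}). This shows that for some $K_0$, which depends on $\ep$ but not on $\dl$, for most $\rho$ none of the events with $K\ge K_0$ occurs. Similarly $|\hh_s(z)-\hh_s(\xi s)|\le c_0|z-\xi s|$ for all $|z-\xi s|\ge s$, except with probability $e^{-c\ka}$. For $\rho\in I$ and small $c_0$ we have $\Delta_s(z,\rho)\ge c_0\min((z-\xi s)^2/s,\,|z-\xi s|)$. Therefore
\[h_s(z)-\rho z-s\chi\ge\hh_s(\xi s)-c_0K_0^2s^{1/3}\qquad\hbox{for all }z,\]
and the claim follows.

Now define
\begin{align*}Y^+(\rho)&=d(\xi s,s;\xi t,t)-\rho^2(t-s),\\
Y^-(\rho)&=\min_z\,\big[\rho z+\la|z|/\ka+d(\xi s+z,s;\xi t,t)\big]-\rho^2(t-s).\end{align*}
Suppose that $\dl\la^2\le\ep$. We use the first inequality of (\ref{early}) at $\rho$ and the second at $\rho\pm\la/\ka$. Then (\ref{var}) shows that for most $\rho$
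\[Y^-(\rho)-3\ep\ka\le\hh_t(\xi t)\le Y^+(\rho)+\ep\ka.\]
By (T3) and Proposition 3(b) we can choose $\la$, independently of $\dl\le1/2$, so that $\int_I\P^0(Y^+-Y^->\ep\ka)\,d\rho\le\ep$ for large $t$.

Let $Y_K^\pm$ be the same quantities with the paths restricted to the tube of Proposition 3(b). The events $Y_K^\pm\ne Y^\pm_{2K}$ satisfy the hypotheses of Proposition 4. When $K$ is of order $\ka$, a union bound shows that the restriction has no effect for any $\rho$ except with probability $e^{-ct}$. So if $K_1$ is large then $Y^\pm=Y_{K_1}^\pm$ for most $\rho$.

The variables $Y_{K_1}^\pm(\rho)$ are independent when the $\rho$ are $CK_1/\dl\ka$ apart. Hence, by Hoeffding's inequality on grids as in the proof of Proposition 4, the integral over $\rho$ of a bounded function of these variables at points within $O(1/\ka)$ of $\rho$ is within $\ep$ of its mean except with probability $e^{-c\ka}$. We apply this first to the indicator of $Y_{K_1}^+-Y_{K_1}^->\ep\ka$, and find that $|\hh_t(\xi t)-Y_{K_1}^+(\rho)|\le C\ep\ka$ for most $\rho$. Then we apply it to $\Psi$ with $\hh_t$ replaced by $Y^+_{K_1}$. So $\Psi$ is within $C\ep$ of a constant except with probability $e^{-c\ka}$. Since $\Psi$ is bounded and $\ep$ is arbitrary, the lemma follows.\qed

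\noi{\bf Proof of Theorem 2}. Given $\ep$, take $c$ from Lemma 10 and let $\beta=\pm c$. Since $0\le\Psi\le1$,
\[\log\E^0e^{\beta\ka\Psi}\le\beta\ka\,\E^0\Psi+c\,\ep\ka+\log2.\]
Using (\ref{upper}) with both signs, and then letting $\ep\to0$, we find that $\E\Psi-\E^0\Psi\to0$. We take for $S$ the subset of $I'$ where the integrand has the larger mean for the lattice gas than for TASEP, and then its complement in $I'$. With (T4) and dominated convergence this gives
\[\int_{I'}\Big|\E\,\psi\big(X_t(\rho,u_1),\ldots,X_t(\rho,u_n)\big)-\E\,\psi\big(\cA(u_1),\ldots,\cA(u_n)\big)\Big|\,d\rho\to0.\]
The interval $I'$ may be taken as close to $I_0$ as we like. Up to an arbitrarily small constant, the indicator of $\{y_i\le s_i,\ i\le n\}$ lies between two functions (\ref{psi}) with large $M$ and slightly shifted $s_i$. Since $F_2$ is continuous, the theorem follows.\qed

\begin{center}{\bf V. Proof of Theorem 3}\end{center}

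Fix $s$. For a given $m$ put $\rho=\sqrt\sigma$ and $x=\lfloor c_1t+c_2\,s\,t^{1/3}\rfloor$. Then $c_1=\xi(\rho)$ and $\rho\,c_2=\chi(\rho)^{2/3}$, so
\[(t+x)^2/4t=m+\chi(\rho)^{2/3}\,s\,t^{1/3}+O(1).\]
The event $x_m(t)\le x$ is the same as the event $h_t(x)\ge m$. Let $\ep>0$, and let $\rho'$ be any density with $|\xi(\rho')\,t-x|\le1$. For large $t$, uniformly in $m$,
\[\P\big(X_t(\rho',0)\le s-\ep\big)\le\P\big(x_m(t)\le x\big)\le\P\big(X_t(\rho',0)\le s+\ep\big).\]
These $\rho'$ form an interval of length $1/t$. As $m$ varies the intervals have bounded overlap, and all but $O(t^{1/3})$ of them lie in $I_0$. We average over $\rho'$, sum over $m$, and apply Theorem 2 with $n=1$ and $u_1=0$. Letting $\ep\to0$ we obtain
\[\frac1t\sum_{\rho_-^2t<m<\rho_+^2t}\left|\,\P\left(\frac{x_m(t)-c_1t}{c_2\,t^{1/3}}\le s\right)-F_2(s)\right|\to0.\]
Distribution functions are monotone and $F_2$ is continuous. So for any $\ep>0$ the supremum over $s$ exceeds by at most $\ep$ the maximum over a fixed finite set of values of $s$. Theorem 3 follows.\qed

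\end{document}
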